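\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{theoremintro}{Theorem}
\newtheorem{corollaryintro}{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{situation}[theorem]{Situation}
\numberwithin{equation}{section}

\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\shO}{\mathcal{O}}
\newcommand{\shL}{\mathcal{L}}
\newcommand{\shM}{\mathcal{M}}
\newcommand{\shS}{\mathcal{S}}
\newcommand{\shU}{\mathcal{U}}
\newcommand{\shW}{\mathcal{W}}
\newcommand{\fom}{\mathfrak{m}}
\newcommand{\foa}{\mathfrak{a}}
\newcommand{\foc}{\mathfrak{c}}
\newcommand{\ehk}{e_{HK}}
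\newcommand{\coker}{\operatorname{coker}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\length}{\operatorname{length}}
\newcommand{\lra}{\longrightarrow}
\newcommand{\STOP}{\textsc{stop}}
\renewcommand{\labelenumi}{(\roman{enumi})}

\begin{document}

\title[Universality of the Hilbert-Kunz multiplicity]
{The universality of the Hilbert-Kunz multiplicity in higher graded dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a standard-graded complete intersection $B$ over $\ZZ$ with the following property. Every real number which is computable in sublinear space is, up to adding an integer, the Hilbert-Kunz multiplicity of a homogeneous ideal of $B$ modulo all primes $p \neq 3$ simultaneously. This covers all real algebraic numbers, all real periods, and also numbers which are not periods. Conversely, Hilbert-Kunz multiplicities in algebras of finite type over $\FF_p$ are computable in quadratic space. The method also gives thirteen explicit quadrics in a four-dimensional ring whose Hilbert-Kunz multiplicity is $\frac{37557}{800}+\frac{\pi}{840\sqrt3}$ for every $p \ne 3$.
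\end{abstract}

\maketitle

\section*{Introduction}

Let $R$ be a Noetherian local or graded ring of dimension $d$ and prime characteristic $p$, and let $I$ be an ideal of finite colength. For $q=p^e$ write $I^{[q]}$ for the ideal generated by the $q$-th powers of the elements of $I$. Monsky proved in \cite{monsky} that
$$ \length (R/I^{[q]}) = \ehk(I)\, q^d + O(q^{d-1}) $$
for a real number $\ehk(I)$, the Hilbert-Kunz multiplicity of $I$. For the maximal ideal one writes $\ehk(R)$. Two questions have accompanied this invariant ever since. What kind of number is it? And if $R$ and $I$ are given by equations with integer coefficients, how does it depend on $p$?

The first answers pointed to rationality. Han and Monsky proved it for diagonal hypersurfaces \cite{hanmonsky}, and Fakhruddin and Trivedi for cones over elliptic curves \cite{fakhruddintrivedi}. Brenner \cite{brennerrational} proved it for all homogeneous ideals in two-dimensional graded domains, by a formula in the slopes of the strong Harder-Narasimhan filtration of the syzygy bundle; the case of the maximal ideal is due independently to Trivedi \cite{trivedi}. At the end of \cite{brennerrational} the question is raised whether the formula has a counterpart in higher dimensions. Later Monsky proposed an irrational example in characteristic two and derived transcendental ones from a conjecture \cite{monskylikely}, \cite{monskytranscendence}; for recent work on this example see \cite{truong}. Irrational values were constructed by Brenner in \cite{brennerirrational}, and transcendental values in \cite{transcendental}. These results show that certain properties fail. They leave open which numbers actually occur for algebraic varieties.

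We show here that, modulo integers, essentially the only restriction comes from computational complexity. This remains true in one fixed graded ring, and with the requirement that the value be the same in all characteristics but one. We say that a real number $\xi$ is \emph{computable in space} $f(b)$ if a Turing machine, given $b$, prints an integer $a$ with $|\xi - a2^{-b}| \le 2^{-b}$ and uses at most $f(b)$ cells of its work tape. As usual the read-only input and the write-only output are not counted. \emph{Sublinear} means $f(b)=o(b)$. Put
$$T=\ZZ[x,y,z]/(x^3+y^3+z^3) \, ,$$
and indicate reduction modulo $p$ by a subscript. Our main result is the following (Theorem \ref{main} and Proposition \ref{upper}).

\begin{theoremintro}
There is an integer $m$ such that the ring $B=T^{\otimes m}[u,v]$ has the following property. Let $\xi$ be a real number which is computable in sublinear space. Then for every sufficiently large integer $c$ there is a homogeneous ideal $I \subset B$ with
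$$\ehk(I_p) = \xi + c \quad \text{for all primes } p \neq 3 \, .$$
Conversely, every Hilbert-Kunz multiplicity in an algebra of finite type over $\FF_p$ is computable in space $O(b^2)$.
\end{theoremintro}

For $p \neq 3$ the ring $B_p$ is a normal standard-graded domain and a complete intersection. The same values occur for maximal ideals of graded rings (Corollary \ref{maximal}). Recall that a real period in the sense of Kontsevich and Zagier \cite{kontsevichzagier} is an absolutely convergent integral of a rational function over a semialgebraic set, both defined over $\QQ$. We obtain the following (Corollary \ref{periods} and Example \ref{primesets}).

\begin{corollaryintro}
Modulo $\ZZ$, every real algebraic number, every real period and Euler's number $e$ is the common value of $\ehk(I_p)$, $p \ne 3$, for some homogeneous ideal $I \subset B$. For some $I$ the common value is not a period.
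\end{corollaryintro}

\begin{corollaryintro}
For every decidable set $\Pi$ of primes there is a homogeneous ideal $I \subset B$ such that, for $p \ne 3$, the number $\ehk(I_p)$ is rational if $p \in \Pi$ and transcendental if $p \notin \Pi$.
\end{corollaryintro}

So in high dimension neither the Hilbert-Kunz multiplicity nor its limit for $p \to \infty$ can be expressed algebraically by finitely many slopes and Chern numbers, or by integrals of algebraic functions defined over $\QQ$.

The proof starts in dimension two. Let $\fom=(x,y,z) \subset T_p$. We regard the pair of linear maps
$$ x^q,\, y^q : \ T_p/\fom^{[q]} \lra T_p/(\fom^2)^{[q]} $$
as a representation of the Kronecker quiver. Brenner's formula determines how it decomposes for $q \to \infty$. Indecomposable blocks of every size $n$ occur, with a rational density of order $n^{-3}$ which is independent of $p$. On tensor products of $T$ the Hilbert-Kunz multiplicity therefore becomes an infinite series. Two factors already give the following (Theorem \ref{pi}).

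\begin{theoremintro}
Let $K$ be a field of positive characteristic $p \neq 3$. In the four-dimensional ring
$K[x_1,y_1,z_1,x_2,y_2,z_2]/(x_1^3+y_1^3+z_1^3,\, x_2^3+y_2^3+z_2^3)$
the ideal $I=(x_1,y_1,z_1)^2+(x_2,y_2,z_2)^2+(x_1x_2-y_1y_2)$ satisfies
$$\ehk(I)= \frac{37557}{800}+\frac{\pi}{840\sqrt3} \, .$$
\end{theoremintro}

With more factors, pairs of blocks act as bounded counters, and the terms of the series count the periodic orbits of a counter machine. The blocks which do not fit together contribute an error. We arrange that this error is a period, and then let the machine subtract it.

Several ideas have earlier sources. Han and Monsky \cite{hanmonsky} computed Hilbert-Kunz functions by decomposing tensor products of modules over a polynomial ring in one variable; we use Kronecker modules instead. A passage from modules to ideals and to maximal ideals appears in \cite{brennerirrational}. Mayr and Meyer \cite{mayrmeyer} simulated bounded counter machines by binomial equations. Machines have been used to prescribe other limit invariants, by Hochman and Meyerovitch for entropies \cite{hochmanmeyerovitch} and by Grabowski for $L^2$-Betti numbers \cite{grabowski}.

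\section{Preliminaries}

For a module $N$ of finite length over a $d$-dimensional ring of characteristic $p$ we put $\ehk(N)= \lim \length(F^{e*}N)/q^d$. Here $F^{e*}N$ is obtained by raising the entries of a presentation matrix to the $q$-th power, so that $\ehk(R/I)$ is what was called $\ehk(I)$ above. In each case below the existence of the limit is part of the computation. Lengths do not change under extension of the ground field.

\begin{situation}
\label{situation}
Let $p \neq 3$ be a prime and $K$ an algebraically closed field of characteristic $p$. Put $T_K=T \otimes K$ and $\fom=(x,y,z)$. Then $E=\operatorname{Proj} T_K$ is an elliptic curve, $\deg \shO(1)=3$, and $T_K= \bigoplus_\mu H^0(E,\shO(\mu))$. The forms $x$ and $y$ have no common zero on $E$.
\end{situation}

On $E$ the Harder-Narasimhan filtration of a vector bundle splits by Serre duality, so indecomposable bundles are semistable. Frobenius pull-backs of semistable bundles on $E$ are semistable \cite[Theorem 2.1]{mehtaramanathan}. We need the formula of \cite{brennerrational} for modules, and on an elliptic curve its proof is short.

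\begin{lemma}
\label{formula}
In Situation \ref{situation}, let $N$ be a graded module of finite length with a presentation $\bigoplus_i T_K(-d_i) \to \bigoplus_j T_K(-c_j)$. Write the kernel $\shS$ of the corresponding map of sheaves on $E$ as a direct sum of semistable bundles $\shS_k$ of rank $r_k$ and degree $-3r_k\nu_k$. Then
$$\ehk(N)= \frac32 \Big( \sum_k r_k\nu_k^2 - \sum_i d_i^2 + \sum_j c_j^2 \Big) \, .$$
\end{lemma}

\begin{proof}
The dimension of $(F^{e*}N)_\mu$ is
$$\sum_j h^0(\shO(\mu-qc_j)) - \sum_i h^0(\shO(\mu-qd_i)) + \sum_k h^0((F^{e*}\shS_k)(\mu)) \, .$$
Each bundle here is semistable of some rank $r$ and degree $3r(\mu-q\nu)$. It has $3r \max(\mu-q\nu,0)$ independent sections if $\mu \ne q\nu$, and at most $r$ if $\mu=q\nu$. For a large constant $C$ the alternating sum vanishes for $\mu>Cq$. Summing over $\mu \le Cq$, each bundle contributes $\pm\frac32 r (C-\nu)^2q^2+O(q)$. The terms containing $C$ cancel, since rank and degree are additive.
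\end{proof}

The next lemma is classical, compare \cite{atiyah}.

\begin{lemma}
\label{semistable}
Let $\shL$ be an invertible sheaf of degree $d \geq 2$ on $E$. The following bundles are semistable.
\begin{enumerate}
\item The kernel $\shM_\shL$ of the evaluation map $H^0(\shL)\otimes \shO \to \shL$.
\item Any extension $0 \to \shL^{-1} \to \shU \to \shO^d \to 0$ with $H^0(\shU)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We show that the dual bundle $\shW$ is indecomposable. In both cases $H^1(\shW)=0$. So a non-zero direct summand $\shW'$ is not trivial, and $h^0(\shW')=\deg \shW'$. In case (i) the summand is globally generated, hence $\deg \shW' \geq \rk \shW'+1$. Since $\deg \shW=\rk \shW+1$, there is only one summand. In case (ii) we have $h^0(\shW)=d$, so the evaluation map of $\shW$ is injective with cokernel $\shL$. In a decomposition of $\shW$ into two non-zero summands, one of them would have bijective evaluation map and would be trivial.
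\end{proof}

We call a graded module over $T^{\otimes m}$ \emph{finite} if it is finitely generated as an abelian group. The last two lemmas of this section will be used to adjust rational summands and to return to ideals.

\begin{lemma}
\label{rational}
Let $m \geq 1$ and $r \in \QQ$. There is a finite graded $T^{\otimes m}$-module $N$ such that $\ehk(N_p)$ is independent of $p \neq 3$ and congruent to $r$ modulo $\ZZ$. There is also one with $\ehk(N_p)=68^m$ for all $p \ne 3$.
\end{lemma}

\begin{proof}
For $j \geq 2$ put $J_j=(x+y)\fom^{j-1}+z^2\fom^{j-2}+(x^j) \subset T$. The forms $x+y$ and $z^2$ cut out the divisor $2o$ on $E$, where $o=(1:-1:0)$. The first two summands of $J_j$ span a subspace of codimension two in degree $j$. This subspace is $H^0(\shL)$ for $\shL=\shO(j)(-2o)$. The syzygy bundle of a basis of it together with $x^j$ is an extension
$$0 \lra \shM_\shL(-j) \lra \shS \lra \shO(-j)(-2o) \lra 0 \, .$$
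The subbundle has rank $k=3j-3$ and degree $-(3jk+k+1)$. It is semistable and has the larger slope, so the sequence splits. Lemma \ref{formula} gives
$$6\,\ehk((J_j)_p)= \frac{(3jk+k+1)^2}{k}+(3j+2)^2-9(3j-1)j^2 \ \in \ \frac1k+\ZZ \, .$$
The Hilbert-Kunz multiplicity is additive in direct sums and multiplicative in tensor products over the ground field, and it equals $3$ for $T/(x,y)$. Since $k$ is an arbitrary positive multiple of $3$, direct sums of the modules $T/J_j \otimes (T/(x,y))^{\otimes (m-1)}$ reach every class in $\QQ/\ZZ$. For $j=2$ the formula gives $68/9$, so the $m$-th tensor power of $(T/J_2)^9$ proves the second statement.
\end{proof}

\begin{lemma}
\label{toideal}
Let $N$ be a finite graded module over $A=T^{\otimes m}$ which is annihilated by $\foa=(x_1^h,y_1^h, \ldots, x_m^h,y_m^h)$. Put $B=A[u,v]$. For every sufficiently large integer $c$ there is a homogeneous ideal $I \subseteq B_+$, containing a power of $B_+$, such that
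$$\ehk(I_p)=\ehk(N_p)+c\,(3h^2)^m \quad \text{for all } p \ne 3 \, .$$
\end{lemma}

\begin{proof}
Present $N$ by homogeneous generators $g_1, \ldots, g_r$ and homogeneous relations $\sum_j \psi_{ij}g_j$. Choose monomials $\mu_1, \ldots, \mu_r$ in $u,v$, all divisible by $v$ and none dividing another, such that $\deg \mu_j-\deg g_j$ is independent of $j$. For $D' \geq D > \max_j \deg \mu_j$ put
$$\foc=(u,v)(\mu_1, \ldots, \mu_r)+(v^D,u^Dv,u^{D'}) \subset \ZZ[u,v] \, .$$
The $\mu_j$ are not in $\foc$. Let $c$ be the number of the other monomials outside $\foc$. It increases by one when $D'$ does. Let $I$ be generated by $\foa$, $\foc$ and the elements $\sum_j \psi_{ij}\mu_j$.

The variables $u,v$ annihilate the $\mu_j$ modulo $\foc$. Therefore
$$A_p[u,v]\big/\big(\foa^{[q]},\, \foc,\, \textstyle\sum_j \psi_{ij}^q\mu_j\big) \ \cong\ F^{e*}N_p \oplus (A_p/\foa^{[q]})^{c}$$
as $A_p$-modules. The base change $u \mapsto u^q$, $v \mapsto v^q$ is free of rank $q^2$ and turns the left side into $B_p/I_p^{[q]}$. Finally $A_p/\foa^{[q]}$ has length $(3h^2q^2)^m$.
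\end{proof}

\section{The case of a pair of linear forms}

A \emph{Kronecker module} $V$ over $K$ consists of two finite-dimensional vector spaces $X,Y$ and two linear maps $x,y: X \to Y$. For $n \geq 0$ define the modules $P_n$ and $Q_n$ by
\begin{align*}
P_n &: \quad X=\langle e_1, \ldots, e_n\rangle, & Y&=\langle f_0, \ldots, f_n\rangle, \\
Q_n &: \quad X=\langle e_1, \ldots, e_{n+1}\rangle, & Y&=\langle f_1, \ldots, f_n\rangle .
\end{align*}
In both cases $xe_i=f_i$ and $ye_i=f_{i-1}$, with the convention $f_0=f_{n+1}=0$ in $Q_n$. By Kronecker's theorem \cite[Chapter XII]{gantmacher} every $V$ is a direct sum of such modules and of a regular module, that is, one on which some linear combination of $x$ and $y$ is bijective. We denote the multiplicities by $[V:P_n]$ and $[V:Q_n]$, and we write $a_+=\max(a,0)$.

Let $D_n$ be the $(n+1)\times n$ matrix with $x$ on the diagonal, $y$ directly below it, and zeros elsewhere. It defines maps $D_n(V): X^n \to Y^{n+1}$ and $D_n^t(V): X^{n+1} \to Y^n$. We have
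\begin{equation}
\label{test}
\begin{aligned}
\dim \ker D_n(V) &= \textstyle\sum_j [V:Q_j]\,(n-j)_+ \, , \\
\dim \coker D^t_n(V) &= \textstyle\sum_j [V:P_j]\,(n-j)_+ \, .
\end{aligned}
\end{equation}
Indeed, $\ker D_n(V)$ consists of the elements of degree $<n$ in the kernel of $x+ty: X[t] \to Y[t]$. That kernel is zero for $P_j$ and for regular modules, and for $Q_j$ it is free on one generator of degree $j$. The second formula follows by duality, which exchanges $P_j$ and $Q_j$.

In Situation \ref{situation} let $V^{(q)}$ be the Kronecker module with $X=T_K/\fom^{[q]}$ and $Y=T_K/(\fom^2)^{[q]}$, the two maps being multiplication by $x^q$ and $y^q$.

\begin{proposition}
\label{weights}
The limits $\alpha_n=\lim [V^{(q)}:P_n]/q^2$ and $\beta_n=\lim [V^{(q)}:Q_n]/q^2$ exist. They are $\alpha_0=3$, $\alpha_1=15/8$ and
\begin{align*}
\alpha_n&=\frac{3}{(3n-5)(3n-2)(3n+1)} \quad (n \geq 2), \\
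\beta_n&=\frac{3}{(3n+2)(3n+5)(3n+8)} \quad (n \geq 0) .
\end{align*}
Moreover, for every $\epsilon>0$ there is an $n_0$ such that the summands of $V^{(q)}$ other than $P_n$ and $Q_n$ with $n \le n_0$ have total dimension at most $\epsilon q^2$ for $q \gg 0$.
\end{proposition}

\begin{proof}
Let $G$ be the cokernel of $D_n: T_K(-1)^n \to T_K^{n+1}$, where $n \geq 0$. Then $\coker D_n(V^{(q)})=F^{e*}(G/\fom^2G)$. We present $G/\fom^2G$ by $D_n$ together with lifts of a basis of $G_2$. On $E$ the matrix $D_n$ gives an exact sequence
$$0 \lra \shO(-1)^n \lra \shO^{n+1} \lra \shO(n) \lra 0 \, .$$
Hence $G_2=H^0(\shO(n+2))$, and the syzygy bundle of our presentation is $\shM_{\shO(n+2)}(-2)$. It is semistable of rank $3n+5$. By Lemma \ref{formula},
\begin{align*}
\ehk(G/\fom^2G)&=\frac32\Big(\frac{(7n+12)^2}{3n+5}-13n-24\Big) \\
&= 5n+\frac{43}{6}+\frac{1}{6(3n+5)} \, .
\end{align*}
For $n=0$ this says that $\dim Y/q^2 \to 36/5$. In the same way the semistability of $\shM_{\shO(1)}$ gives $\dim X/q^2 \to 9/4$. Adding $n\dim X-(n+1)\dim Y$ we pass from the cokernel to the kernel. The system \eqref{test} is triangular, so the $\beta_j$ exist and
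\begin{equation}
\label{betasum}
\sum_j \beta_j (n-j)_+ = \frac{n}{20}-\frac1{30}+\frac1{6(3n+5)} \qquad (n \geq 0).
\end{equation}

Now let $G$ be the cokernel of $D_n^t: T_K(-1)^{n+1} \to T_K^n$, where $n \geq 1$. The exact sequence
$$0 \lra \shO(-n-1) \lra \shO(-1)^{n+1} \lra \shO^n \lra 0$$
shows that $G_2=H^1(\shO(1-n))$. The syzygy bundle $\shS$ of the analogous presentation of $G/\fom^2G$ is an extension
$$0 \lra \shO(1-n) \lra \shS(2) \lra G_2 \otimes \shO \lra 0$$
whose connecting map $G_2 \to H^1(\shO(1-n))$ is bijective. For $n \geq 2$ it is semistable of rank $3n-2$ by Lemma \ref{semistable} (ii), and Lemma \ref{formula} gives the value $\frac32\big(\frac{(7n-5)^2}{3n-2}-13n+11\big)$. For $n=1$ the bundle $\shS(2)$ is an extension of $\shO$ by $\shO$, and the value is $3$. So the $\alpha_j$ exist and
\begin{equation}
\label{alphasum}
\sum_j \alpha_j (n-j)_+ = 5n-\frac{13}{6}+\frac1{6(3n-2)} \qquad (n \geq 1).
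\end{equation}

Taking second differences in \eqref{betasum} and \eqref{alphasum} gives the stated values. Letting $n \to \infty$ gives
\begin{equation}
\label{moments}
\sum \alpha_j=5, \quad \sum j\alpha_j=\frac{13}{6}, \quad \sum \beta_j=\frac1{20}, \quad \sum j\beta_j=\frac1{30} \, .
\end{equation}
Hence $\sum j\alpha_j+\sum (j+1)\beta_j=9/4$ and $\sum (j+1)\alpha_j+\sum j\beta_j=36/5$. These are the limits of $\dim X/q^2$ and $\dim Y/q^2$, which proves the last statement.
\end{proof}

We write $w(P_n)=\alpha_n$ and $w(Q_n)=\beta_n$. To a Kronecker module we attach the four spaces $X$, $Y$, $Y/xX$ and $Y/yX$. The \emph{basic maps} are the identities of these spaces and the maps induced by $x$ and $y$ from $X$ to the other three. A \emph{pattern} $\Phi$ in $m$ arguments is a block matrix of the following kind. Its source and target are finite direct sums of spaces $W_1 \otimes \cdots \otimes W_m$, where $W_l$ is one of the four spaces of the $l$-th argument. Its blocks are integer linear combinations of tensor products of basic maps.

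A pattern gives a linear map $\Phi(V_1, \ldots, V_m)$ for any Kronecker modules $V_l$. We may also substitute $x,y: T/\fom \to T/\fom^2$ for every argument. This gives a homomorphism of $T^{\otimes m}$-modules, whose cokernel we call $N(\Phi)$.

\begin{proposition}
\label{series}
For every pattern $\Phi$ there is a rational number $r(\Phi)$ such that for all $p \neq 3$
$$\ehk(N(\Phi)_p)= r(\Phi)+\sum_{V_1, \ldots, V_m} w(V_1)\cdots w(V_m) \dim \ker \Phi(V_1, \ldots, V_m) \, .$$
Here each $V_l$ runs through the modules $P_n$ and $Q_n$ in characteristic $p$.
\end{proposition}

\begin{proof}
The functor $F^{e*}$ is right exact, replaces $x,y$ by $x^q,y^q$, and fixes integer coefficients. So $F^{e*}(N(\Phi) \otimes K)=\coker \Phi(V^{(q)}, \ldots, V^{(q)})$. The dimension of $\coker \Phi(V_1, \ldots, V_m)$ is additive for direct sums in each argument, and it is bounded by a constant times $\prod_l \dim V_l$. Divide by $q^{2m}$ and apply Proposition \ref{weights}. This gives the displayed series with the cokernel in place of the kernel, and without $r(\Phi)$. The difference between the two series is the weighted dimension of the target minus that of the source. By \eqref{moments} the four spaces have weighted dimensions $9/4$, $36/5$, $5$ and $5$. So the difference is rational and independent of $p$.
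\end{proof}

We now look at two arguments $V=(X,Y)$ and $V'=(X',Y')$, each of the form $P_n$ or $Q_n$, and at the maps
\begin{align*}
\sigma&=x\otimes x: X \otimes X' \to Y \otimes Y', & \rho_-&= y \otimes 1: X \otimes X' \to (Y/xX) \otimes X', \\
\tau&=y\otimes y: X \otimes X' \to Y \otimes Y', & \rho_+&= x \otimes 1: X \otimes X' \to (Y/yX) \otimes X'.
\end{align*}
Call the $e_i \otimes e_j$ \emph{vertices} and the non-zero $f_i \otimes f_j$ \emph{edges}. The vertices with a given value of $i-j$ form a \emph{segment} $v_0, \ldots, v_n$, ordered by increasing $i$, and we call $n$ its \emph{capacity}. Consecutive vertices are joined by the \emph{inner edge} $\sigma(v_k)=\tau(v_{k+1})$.

We say that the lower end of the segment has an \emph{outer edge} if $\tau(v_0) \neq 0$, and that it is \emph{marked} if $\rho_-(v_0) \neq 0$. For the upper end we use $\sigma(v_n)$ and $\rho_+(v_n)$ instead. The maps $\rho_-$ and $\rho_+$ vanish on all other vertices of the segment. Each of the four maps sends a vertex to a basis vector or to zero, and no basis vector is hit from two different segments. An end is \emph{good} if it is marked and has no outer edge, and \emph{bad} otherwise. A segment is good if both its ends are.

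\begin{lemma}
\label{segments}
\begin{enumerate}
\item The number of segments without outer edges is $0$ for $(P_n,P_k)$, it is $n+k+1$ for $(Q_n,Q_k)$, and it is $(n-k)_+$ for $(P_n,Q_k)$ and for $(Q_k,P_n)$.
\item The pair $(P_{n+1},Q_n)$ has exactly one good segment, and its capacity is $n$. No other pair has a good segment.
\end{enumerate}
\end{lemma}

\begin{proof}
A lower end has no outer edge exactly when, in a factor of type $Q$, it has the index $1$. An upper end has none exactly when, in a factor $Q_k$, it has the index $k+1$. This gives (i). Marks occur only if the first factor is of type $P$, and then exactly at its first and last index. So a good segment runs through all indices of a first factor of type $P$ and through all indices of a second factor of type $Q$. This gives (ii).
\end{proof}

\begin{theorem}
\label{pi}
Let $I=(x_1,y_1,z_1)^2+(x_2,y_2,z_2)^2+(x_1x_2-y_1y_2) \subset T \otimes T$. For all $p \neq 3$,
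$$\ehk(I_p)=\frac{37557}{800}+\frac{\pi}{840\sqrt3} \, .$$
\end{theorem}

\begin{proof}
We have $(T \otimes T)/I=N(\sigma-\tau)$. The kernel of $\sigma-\tau$ has one basis vector for each segment without outer edges, namely the sum of its vertices. Proposition \ref{series} and Lemma \ref{segments} give
$$\ehk(I_p)=\Big(\frac{36}5\Big)^2-\Big(\frac94\Big)^2+\sum_{n,k}\beta_n\beta_k(n+k+1)+2\sum_{n,k}\alpha_n\beta_k(n-k)_+ \, .$$
The first sum is $7/1200$ by \eqref{moments}. By \eqref{alphasum} and \eqref{moments}, the sum $\sum_n \alpha_n(n-k)_+$ equals $13/6$ for $k=0$ and $1/(6(3k-2))$ for $k \geq 1$. So the last term is $13/80+S$, where
\begin{align*}
S&=\sum_{k \geq 1}\frac1{(3k-2)(3k+2)(3k+5)(3k+8)} \\
&=\sum_{k \geq 1}\Big(\frac{1/280}{3k-2}-\frac{1/72}{3k+2}+\frac{1/63}{3k+5}-\frac{1/180}{3k+8}\Big)\\
&=\frac1{2400}+\frac1{280}\sum_{j \geq 0}\Big(\frac1{3j+1}-\frac1{3j+2}\Big)
=\frac1{2400}+\frac{1}{280}\cdot\frac{\pi}{3\sqrt3} \, .
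\end{align*}
Finally $\frac{18711}{400}+\frac7{1200}+\frac{13}{80}+\frac1{2400}=\frac{37557}{800}$.
\end{proof}

\section{The case of a counter machine}

A \emph{counter machine} $M$ has finitely many counters and finitely many instructions. An instruction $\nu$ names a counter, a direction (up or down), a matrix $H_\nu \in \operatorname{SL}_2(\ZZ)$, and two successors $\nu'$ and $\nu''$. A successor is an instruction or the symbol \STOP.

To run the machine we give each counter $l$ a capacity $n_l$. A \emph{configuration} is an instruction together with a value in $\{0, \ldots, n_l\}$ for each counter $l$. If the named counter can be moved by one in the named direction, it is moved and the machine continues with $\nu'$. This is the \emph{move branch}. Otherwise the values stay as they are and the machine continues with $\nu''$. This is the \emph{end branch}. A \emph{cycle} is a periodic orbit of configurations, and its \emph{holonomy} $H$ is the product of the matrices $H_\nu$ along it, defined up to conjugation. When all capacities are equal to $n$ we put
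$$z_p(M,n)=\sum_{\text{cycles}} \dim \ker \big(H-1: \FF_p^2 \to \FF_p^2\big) \, .$$

Good segments will serve as counters. To keep the other segments under control we make the machine inspect both ends of every counter before each step. Suppose that $M$ has the counters $1, \ldots, \kappa-2$, and add two new counters $a$ and $a'$. Consider the following \emph{stages}, in which all matrices are the identity.
\begin{itemize}
\item $\operatorname{empty}(l)$: move $l$ down and repeat. The end branch is the exit.
\item $\operatorname{transfer}(l,l')$: move $l$ down, move $l'$ up, and repeat. The end branch of $l$ is the exit, and that of $l'$ leads to \STOP.
\item $\operatorname{race}(l)$: move $l$ up, move $a'$ up, and repeat. The end branch of $l$ is the exit, and that of $a'$ leads to \STOP.
\item $\operatorname{full}$: move $a'$ up. The end branch is the exit, and the move branch leads to \STOP.
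\end{itemize}
Let $\operatorname{compare}(l)$ be the sequence
$$\operatorname{empty}(l),\ \operatorname{empty}(a'),\ \operatorname{race}(l),\ \operatorname{full},\ \operatorname{empty}(l),\ \operatorname{empty}(a') \, .$$
The \emph{check} is $\operatorname{compare}(a)$, followed for $l=1, \ldots, \kappa-2$ by $\operatorname{transfer}(l,a)$, $\operatorname{compare}(l)$, $\operatorname{transfer}(a,l)$. The machine $\widehat M$ is obtained by placing a separate copy of the check in front of every instruction $\nu$ of $M$, and redirecting all jumps to $\nu$ to the beginning of this copy. Three properties are immediate.
\begin{itemize}
\item[(C1)] From every configuration inside a check, the machine stops or leaves the check after finitely many steps.
\item[(C2)] A check which is entered at its beginning is completed if and only if all $\kappa$ capacities are equal. It then restores the counters of $M$ and leaves $a$ and $a'$ at zero.
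\item[(C3)] Each stage has exactly one exit. For each end of each counter there is a stage whose exit is an end branch at this end.
\end{itemize}

We attach to $M$ a pattern $\Phi_M$ in $2\kappa$ arguments, grouped into one pair $(V_l,V_l')$ for each counter of $\widehat M$. An element of the source consists of a vector
$$\varphi_\nu \in K^2 \otimes \bigotimes_{l=1}^\kappa (X_l \otimes X_l')$$
for each instruction $\nu$ of $\widehat M$. Put $\varphi_{\text{\STOP}}=0$. For each $\nu$ the pattern has the two components
\begin{align*}
&\sigma \varphi_\nu - H_\nu \tau \varphi_{\nu'}, \qquad \rho_+\varphi_\nu-H_\nu\rho_+\varphi_{\nu''} && \text{if the direction is up,}\\
&\tau \varphi_\nu - H_\nu \sigma \varphi_{\nu'}, \qquad \rho_-\varphi_\nu-H_\nu\rho_-\varphi_{\nu''} && \text{if the direction is down.}
\end{align*}
Here $\sigma,\tau,\rho_\pm$ act on the pair belonging to the counter named by $\nu$, and $H_\nu$ acts on $K^2$. Each component is homogeneous, so $N(\Phi_M)$ is a finite graded $T^{\otimes 2\kappa}$-module. Put $\omega_n=\alpha_{n+1}\beta_n$.

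\begin{proposition}
\label{machine}
There are a rational number $r(M)$ and a real period $\gamma(M)$ such that for all $p \neq 3$
$$\ehk(N(\Phi_M)_p)=r(M)+\gamma(M)+\sum_{n \geq 0} \omega_n^\kappa \, z_p(M,n) \, .$$
\end{proposition}

\begin{proof}
We apply Proposition \ref{series} and put $r(M)=r(\Phi_M)$. The kernel of $\Phi_M$ is a direct sum, with one summand for each choice of a segment in each of the $\kappa$ pairs. Fix such a choice, and give the counters the capacities of these segments. The coordinates of the $\varphi_\nu$ then form a function $\varphi$ from the configurations of $\widehat M$ to $K^2$.

We write out the equations for an instruction $\nu$ with direction up; the other direction is symmetric. The inner edges give the equations $\varphi(c)=H_\nu\varphi(c')$ for all steps $c \to c'$ along the move branch. An outer edge at the upper end says that $\varphi_\nu$ vanishes at that end. An outer edge at the lower end says that $\varphi_{\nu'}$ vanishes at that end. A mark at the upper end gives $\varphi(c)=H_\nu\varphi(c')$ for all steps $c \to c'$ along the end branch. If the upper end has both a mark and an outer edge, we may replace this last equation by $\varphi(c')=0$. Altogether the system consists of
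\begin{itemize}
\item[(a)] the equations $\varphi(c)=H_\nu\varphi(c')$ for all steps $c \to c'$ between configurations, except those which take an end branch at a bad end;
\item[(b)] the equations $\varphi(c)=0$ for certain configurations, which we call \emph{null}. These come from outer edges and from jumps to \STOP.
\end{itemize}

\emph{Suppose first that all chosen segments are good.} Then every step occurs in (a), and the null configurations are those which jump to \STOP. A solution vanishes on all configurations which eventually stop. It is determined by its values on the cycles, and on each cycle it is given by an arbitrary fixed vector of the holonomy. By (C1), every cycle of $\widehat M$ runs through complete checks. By (C2) there are no cycles unless all capacities have a common value $n$. In that case the cycles of $\widehat M$ correspond to those of $M$, with the same holonomy. By Lemma \ref{segments} (ii), the choices of good segments contribute $\sum_n \omega_n^\kappa z_p(M,n)$ to the series.

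\emph{Suppose now that some end is bad.} Consider the directed graph of the steps in (a). By (C3) no path in it runs through a complete check, so by (C1) it has no cycles. At most one arrow leaves each configuration. Hence each connected component is a tree directed towards a unique sink. The $H_\nu$ are invertible in every characteristic. So the space of solutions has dimension twice the number of \emph{free} sinks, by which we mean sinks that cannot be reached from a null configuration by a path of length $\geq 0$. This number does not depend on $p$. Let $\gamma(M)$ be the total contribution of these choices to the series. It remains to show that it is a period.

Fix the type of each of the $2\kappa$ arguments: $P_0$, $P_1$, $P_n$ with $n \geq 2$, or $Q_n$. Let $\mathbf n \in \NN^{2\kappa}$ be the vector of their subscripts. A choice of segments and a configuration together amount to an instruction and a vector $\mathbf i \in \NN^{2\kappa}$ of indices of basis vectors, where $i_l \le n_l+1$. Whether a given end of a chosen segment is bad, whether the configuration is null, and which arrow leaves it, are Boolean combinations of linear inequalities in $(\mathbf n,\mathbf i)$.

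A path meets at most two checks, so it passes through a bounded number of stages. Within a stage it consists of boundedly many single steps and some number $h$ of full rounds of a loop. Each round adds a fixed vector to $\mathbf i$ and moves each coordinate monotonically. So $h$ rounds are possible exactly when the initial and the final index vector lie in the allowed box. Hence reachability is definable in Presburger arithmetic, the first order theory of $(\NN,+,\le)$. For each instruction, the set $\Sigma$ of those $(\mathbf n,\mathbf i)$ which have a bad end and represent a free sink is therefore definable as well.

Every such set is a finite disjoint union of sets $\mathbf a+\NN \mathbf v_1+\ldots+\NN \mathbf v_k$ with linearly independent vectors $\mathbf v_j$ of natural numbers \cite{ginsburgspanier}, \cite{ito}. Since $i_l \le n_l+1$ on $\Sigma$, each $\mathbf v_j$ has a non-zero $\mathbf n$-part. So $\sum_{(\mathbf n,\mathbf i) \in \Sigma} \mathbf t^{3\mathbf n}$ converges on the open unit cube to a rational function with rational coefficients. Now
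$$\alpha_n=\frac16\int_0^1 t^{3n-6}(1-t^3)^2dt \ \ (n \geq 2), \qquad \beta_n=\frac16\int_0^1 t^{3n+1}(1-t^3)^2dt \, ,$$
and $\alpha_0$, $\alpha_1$ are rational. By monotone convergence, the sum over $\Sigma$ of the products of the weights is the integral over the unit cube of a non-negative rational function with rational coefficients. It is finite, so it is a period. The number $\gamma(M)$ is twice a finite sum of such integrals.
\end{proof}

The machine will have to know its own error $\gamma(M)$. For this we let the program enter in a simple way. A \emph{chain of length} $s$ is a sequence of instructions $\nu_1, \ldots, \nu_s$ which all move the same counter up, have the identity matrix, and have \STOP\ as end branch. The move branch of $\nu_j$ leads to $\nu_{j+1}$ for $j<s$, and there are no other jumps to $\nu_2, \ldots, \nu_s$.

\begin{lemma}
\label{affine}
Let $M_s$, $s \geq 1$, be counter machines which differ only in the length $s$ of one chain. Then the numbers $\gamma(M_s)$ constructed above satisfy
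$$\gamma(M_s)=\gamma(M_1)+(s-1)\big(\gamma(M_2)-\gamma(M_1)\big) \, .$$
\end{lemma}

\begin{proof}
Fix a choice of segments with a bad end. By (C3) choose a stage whose exit is an end branch at this end. Cut each of the checks in front of $\nu_1, \ldots, \nu_s$ at this exit. No equation of type (a) crosses a cut. So the system (a), (b) is a direct sum of the $s-1$ systems between consecutive cuts and of one remaining system. The former are all isomorphic, and neither they nor the remaining system depend on $s$. Thus the dimension of the space of solutions is an affine function of $s$. Now sum over all choices.
\end{proof}

\section{Main results}

We use two standard facts about space. First, sums and products of lists of integers, and quotients of integers, are computable in space logarithmic in the length of the input \cite{hesse}. Second, algorithms can be composed without storing the intermediate results, by recomputing each symbol when it is needed. The space required is the sum of the spaces of the algorithms and of pointers into the intermediate results. In particular, the real numbers computable in sublinear space form a $\QQ$-algebra.

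Yoshinaga \cite{yoshinaga} and Tent and Ziegler \cite{tentziegler} have bounded the computational complexity of periods. We need a bound of a different kind.

\begin{lemma}
\label{periodspace}
Every real period is computable in space $O(\log^2 b)$.
\end{lemma}

\begin{proof}
The complex numbers whose real and imaginary parts are computable in this space form a field. It contains the algebraic numbers, since Newton's iteration from a fixed starting value needs $O(\log b)$ steps, each on numbers with $O(b)$ digits.

By a theorem of Ayoub \cite[Section 2.2]{ayoub}, every period has the form $(2\pi i)^{-k}\int_{[0,1]^n} f$. Here $f=\sum_\nu a_\nu z^\nu$ is a complex power series which converges on a polydisc of radius $>1$ and is algebraic over $\QQ(z_1, \ldots, z_n)$. Since $\pi=\int_0^1 6\sqrt3\,dz/(3+z^2)$ is itself such an integral, it is enough to treat
$$\int_{[0,1]^n} f=\sum_\nu \frac{a_\nu}{(\nu_1+1)\cdots(\nu_n+1)} \, .$$
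The series converges geometrically, so we may restrict it to $|\nu|=O(b)$.

The formal series $f$ has only finitely many conjugates under $\operatorname{Aut}(\CC)$, so its coefficients lie in a number field. By Denef and Lipshitz \cite[Theorem 6.2]{deneflipshitz}, an algebraic power series in $n$ variables is the diagonal of a rational power series in $2n$ variables. That is, $a_\nu$ is the coefficient of $z^\nu z'^{\,\nu}$ in $g/(1-h)$, for fixed polynomials $g,h$ with algebraic coefficients and $h(0)=0$. Expand the powers $h^j$ with $j \le 2|\nu|$ by the multinomial theorem. The truncated series becomes an explicit sum of $b^{O(1)}$ terms. Each term is a product of a multinomial coefficient, the inverses of the $\nu_l+1$, and a bounded number of powers of fixed algebraic numbers with exponents $O(b)$. All factors have size $2^{O(b)}$, so it suffices to know these algebraic numbers to $O(b)$ digits. The powers are obtained by $O(\log b)$ successive squarings and multiplications, and the rest takes logarithmic space.
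\end{proof}

Number the Turing machines by the integers $s \geq 1$. Their inputs below are written in binary.

\begin{lemma}
\label{universal}
There are an integer $\kappa$ and counter machines $M_s$ with $\kappa-2$ counters, differing only in the length $s$ of one chain, together with finite sets $Z_s(n) \subset \NN^2$ and numbers $\epsilon_s>0$, such that the following hold.
\begin{enumerate}
\item $z_p(M_s,n)$ is the number of pairs $(t,i) \in Z_s(n)$ with $p \mid t$.
\item If $(t,i) \in Z_s(n)$, then $n=2^\ell$ for some $\ell$, and the Turing machine $s$ accepts $(s,\ell,t,i)$.
\item If the Turing machine $s$ accepts $(s,\ell,t,i)$ using at most $\epsilon_s\ell$ cells, the input included, then $(t,i) \in Z_s(2^\ell)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a universal Turing machine with one tape which simulates the machine $s$ with a loss of space by a constant factor depending on $s$. Following Minsky \cite[Chapter 11]{minsky}, store the two halves of its tape as the digits of two counters. One step then consists of multiplications, divisions with remainder and additions involving only fixed constants. Two further counters hold $t$ and $i$. The machine $M_s$ runs the following program, and it stops whenever a number to be stored exceeds the capacity $n$.
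\begin{itemize}
\item[1.] Execute one instruction with the matrix $L=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$ on a scratch counter. Empty all counters except $t$ and $i$.
\item[2.] Put $s$ into a counter by means of the chain.
\item[3.] Fill a counter and halve it repeatedly. Stop unless $n$ is a power $2^\ell$.
\item[4.] Write $(s,\ell,t,i)$ on the simulated tape, using copies of $t$ and $i$. Run the universal machine for at most $n$ steps, to simulate the machine $s$ on this input. Stop unless it accepts.
\item[5.] Using a copy of $t$, execute $t$ times an instruction with the matrix $U=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ on a scratch counter. Return to 1.
\end{itemize}
All other matrices are the identity. The number of counters does not depend on $s$.

No loop needs more than $n$ repetitions. So we can write the program in such a way that, apart from the return to 1, every loop moves a counter of its own in one direction, and the body of the loop does not touch this counter. Then from every configuration whatsoever the machine either stops or arrives at the beginning of step 1. A complete pass preserves $t$ and $i$, and its outcome depends only on them. Let $Z_s(n)$ be the set of pairs $(t,i)$ for which the pass is completed. There is exactly one cycle for each such pair, and there are no other cycles. The holonomy is $LU^t$, and $LU^t-1=\left(\begin{smallmatrix}0&t\\1&t\end{smallmatrix}\right)$. This proves (i) and (ii).

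A halting computation of the universal machine on $k$ cells takes $2^{O(k)}$ steps, and its tape is coded by numbers of size $2^{O(k)}$. This proves (iii) for $\epsilon_s$ small enough.
\end{proof}

\begin{situation}
\label{mainsituation}
Let $\kappa$ and $M_s$ be as in Lemma \ref{universal}. Put $m=2\kappa$ and $B=T^{\otimes m}[u,v]$. For $j \geq 1$ put $\lambda_j=\omega_n^\kappa$ with $n=2^{j^2}$. By Proposition \ref{weights} these are explicit rational numbers, they decrease, and $\log_2 (1/\lambda_j)=6\kappa j^2+O(1)$.
\end{situation}

\begin{lemma}
\label{digits}
Let $\eta \geq 0$ be computable in space $f(b)$, where $f$ is non-decreasing. There are integers $d_j \geq 0$ with $\eta=\sum_{j \geq 1} d_j\lambda_j$, such that $d_j=2^{O(j)}$ and $d_j$ is computable in space $O\big(f(O(j^2))+j\log (j+1)\big)$. For $\eta$ in a bounded interval the constants are uniform, and $\eta$ enters only through calls to its approximation algorithm.
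\end{lemma}

\begin{proof}
From an approximation to $O(j^2)$ digits we get a dyadic number $\eta^{(j)}$ with $\eta-\lambda_j \le \eta^{(j)} \le \eta$. Put $S_0=0$ and
$$d_j=\big\lfloor (\eta^{(j)}-S_{j-1})/\lambda_j\big\rfloor_+ \, , \qquad S_j=S_{j-1}+d_j\lambda_j \, .$$
By induction $\eta-2\lambda_j<S_j \le \eta$. So the series converges to $\eta$, and $d_j \le 2\lambda_{j-1}/\lambda_j=2^{O(j)}$ for $j \geq 2$. The list $(d_1, \ldots, d_j)$ is computed from $(d_1, \ldots, d_{j-1})$ and $\eta^{(j)}$ by arithmetic on integers with $j^{O(1)}$ digits, hence in space $O(\log (j+1))$. Compose $j$ of these algorithms. At any moment at most one call to the approximation algorithm is active.
\end{proof}

We can now prove the main theorem. Theorem 1 of the introduction uses the case where all $\eta_p$ are zero.

\begin{theorem}
\label{main}
Let $B$ be as in Situation \ref{mainsituation}, and let $\xi$ be a real number which is computable in sublinear space. For each prime $p$ let a real number $\eta_p \geq 0$ be given. Assume that $\eta_p=O(p^{-k})$ for every $k$, and that one algorithm, given $p$ and $b$, computes $\eta_p$ in space $o(b)+O(\log p)$.

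Then for every sufficiently large integer $c$ there is a homogeneous ideal $I \subseteq B_+$, containing a power of $B_+$, such that
$$\ehk(I_p)=c+\xi+\eta_p$$
for almost all primes $p$, and for all $p \neq 3$ with $\eta_p=0$. For the remaining primes $p \neq 3$ the two sides differ by a rational number.
\end{theorem}

\begin{proof}
By Lemma \ref{affine} there is an integer $C$ such that
$$\eta_0(s):=\xi-\gamma(M_s)+Cs \geq 0 \quad \text{for all } s \geq 1 \, .$$
By Lemmas \ref{affine} and \ref{periodspace}, one algorithm computes $\eta_0(s)$ from $s$ and $b$, and for each fixed $s$ it works in sublinear space. Let $d_j(s,0)$ be the digits of $\eta_0(s)$ from Lemma \ref{digits}. For a prime $t$ let $d_j(s,t)$ be the digits of $\eta_t$. Consider the Turing machine which accepts $(s,\ell,t,i)$ if and only if
$$\ell=j^2 \text{ for some } j \geq 1, \qquad t \text{ is zero or a prime}, \qquad 0 \le i<d_j(s,t) \, .$$
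From now on let $s$ be the number of this machine.

We estimate the space on accepted inputs as $j \to \infty$. If $t$ is a prime and $d_j(s,t)>0$, then $\eta_t \geq \lambda_j$. The decay of $\eta_t$ then gives $\log t=o(j^2)$, uniformly in $t$. The number $i$ has $O(j)$ digits. Trial division tests $t$ for primality in space $O(\log t)$. By Lemma \ref{digits}, the whole computation takes space $o(j^2)=o(\ell)$, the input included.

By Lemma \ref{universal} there is therefore a $j_0$ such that for $j \geq j_0$ the set $Z_s(2^{j^2})$ consists of all accepted pairs $(t,i)$. For $j<j_0$ it consists of some of them, and all other sets $Z_s(n)$ are empty. Among the values of $t$ which occur, only $0$ and $p$ are divisible by $p$. Hence
$$\sum_n \omega_n^\kappa z_p(M_s,n)=(\eta_0(s)-\delta_0)+(\eta_p-\delta_p) \, ,$$
where $\delta_t$ is a rational number with $0 \le \delta_t \le \sum_{j<j_0}d_j(s,t)\lambda_j$. The number $\delta_0$ does not depend on $p$, and $\delta_p=0$ as soon as $\eta_p<\lambda_{j_0}$. In Proposition \ref{machine} the period $\gamma(M_s)$ now cancels, and we obtain
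$$\ehk(N(\Phi_{M_s})_p)=r+\xi+\eta_p-\delta_p \qquad (p \neq 3)$$
with the rational number $r=r(M_s)+Cs-\delta_0$.

Add a direct summand from Lemma \ref{rational} to make $r$ an integer, and call the resulting module $N$. Let $N'$ be the module of Lemma \ref{rational} with multiplicity $68^m$. Choose a power $h$ of $3$ such that the ideal $\foa$ of Lemma \ref{toideal} annihilates $N$ and $N'$. Apply that lemma to the modules $N \oplus (N')^{k}$ with $0 \le k<(3h^2)^m$. Since $68^m$ and $(3h^2)^m$ are coprime, we obtain all sufficiently large integers $c$.
\end{proof}

\begin{corollary}
\label{maximal}
For each ideal $I$ in Theorem \ref{main} there is a finitely generated graded ring $R$ with $R_0=\ZZ$ such that $\ehk(R_p)=\ehk(I_p)$ for all $p \neq 3$.
\end{corollary}

\begin{proof}
Put $R=\ZZ \oplus I \subseteq B$. Then $B/R$ is a finitely generated abelian group, so $R$ is a finitely generated ring. The map $R_p \to B_p$ has kernel and cokernel of finite length, and the irrelevant ideal of $R_p$ generates $I_p$. So the two Hilbert-Kunz functions differ by a bounded amount.
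\end{proof}

\begin{corollary}
\label{periods}
Let $\xi$ be a real period, for example a real algebraic number, or let $\xi=e$. For all large integers $c$ there is a homogeneous ideal $I \subset B$ with $\ehk(I_p)=\xi+c$ for all $p \neq 3$. The same holds for some real number $\xi$ which is not a period.
\end{corollary}

\begin{proof}
For periods use Lemma \ref{periodspace}, and for $e$ use the series $\sum 1/n!$. By the space hierarchy theorem there is a set $S$ of positive integers such that $n \in S$ can be decided in space $O(\sqrt n)$, but not in space $O(\log^2 n)$. The number $\xi=\sum_{n \in S}4^{-n}$ is computable in sublinear space. An approximation within $4^{-n-2}$ determines the parity of the integer nearest to $4^n\xi$, and hence whether $n \in S$. So $\xi$ is not a period by Lemma \ref{periodspace}.
\end{proof}

Some restriction on space is necessary in Theorem \ref{main}.

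\begin{proposition}
\label{upper}
Let $R$ be of finite type over $\FF_p$, and let $I$ be primary to a maximal ideal. Then $\ehk(I)$ is computable in space $O(b^2)$.
\end{proposition}

\begin{proof}
By Monsky's estimate \cite{monsky} it is enough to compute $\dim_{\FF_p}R/I^{[q]}$ for one $q=2^{O(b)}$. Write $R$ as a quotient of $\FF_p[X_1, \ldots, X_n]$, and choose monic polynomials $g_l(X_l)$ which map into $I$. For every polynomial $f$ over $\FF_p$ we have $f^q=f(X_1^q, \ldots, X_n^q)$. Consider multiplication by the equations of $R$ and by the $q$-th powers of generators of $I$ on the algebra $\FF_p[X]/(g_1(X_1^q), \ldots, g_n(X_n^q))$. In the monomial basis this presents $R/I^{[q]}$ as the cokernel of a matrix of size $2^{O(b)}$, whose entries are computable in space $O(b)$. The rank of a matrix of size $k$ over $\FF_p$ is computable in space $O(\log^2 k)$, by the parallel algorithm of Mulmuley \cite{mulmuley}.
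\end{proof}

\section{Remarks and Examples}

\begin{example}
\label{primesets}
Let $\Pi$ be a set of primes whose complement is recursively enumerable, for instance a decidable set. Choose an algorithm which halts on the prime $p$ exactly when $p \notin \Pi$, and let $\theta(p)$ be its running time. Put
$$\eta_p=\pi \cdot 2^{-(p+\theta(p))^2} \ \text{ for } p \notin \Pi, \qquad \eta_p=0 \ \text{ for } p \in \Pi \, .$$
To compute $\eta_p$ to $b$ digits, run the algorithm for $\lceil\sqrt{b+2}\,\rceil$ steps. If it has not halted, print $0$; otherwise shift an approximation of $\pi$. This takes space $O(\sqrt b+\log p)$. Theorem \ref{main} with $\xi=0$ gives an integer $c$ and an ideal $I \subset B$ such that $\ehk(I_p) \to c$. For $p \neq 3$ the multiplicity equals $c$ if $p \in \Pi$, and it is transcendental if $p \notin \Pi$. For example, it can be rational exactly at the Mersenne primes, or exactly at the twin primes.
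\end{example}

\begin{example}
Let $R \subset T_p \otimes T_p$ be the subalgebra generated by the thirteen quadrics of Theorem \ref{pi}. After halving degrees it is a standard-graded domain of dimension four, over which $T_p \otimes T_p$ is finite. If $k$ is the function field of the product of the two cubic curves, the two quotient fields are $k(x_1^2,x_1x_2,x_2^2) \subset k(x_1,x_2)$. So the rank is two, and for all $p \neq 3$
$$\ehk(R)=\frac{37557}{1600}+\frac{\pi}{1680\sqrt3} \, .$$
\end{example}

\begin{remark}
Up to a polynomial change of scale, Theorem \ref{main} and Proposition \ref{upper} match. Let $S$ be a set of positive integers, and fix $p \neq 3$. Then $n \in S$ can be decided in space polynomial in $n$ if and only if, for some $k \geq 1$, the number $\sum_{n \in S}4^{-n^k}$ is congruent modulo $\ZZ$ to a Hilbert-Kunz multiplicity in an algebra of finite type over $\FF_p$. Indeed, $b$ digits of this number determine, and are determined by, the membership of the integers $n$ up to about $(b/2)^{1/k}$.
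\end{remark}

\begin{remark}
Three points remain open here. We do not determine the exact set of values between the space bounds $o(b)$ and $O(b^2)$. The integer $c$ in Theorem \ref{main} grows with the program for $\xi$, so the theorem gives no information about small values. Finally, we have made no attempt to minimize $m$. Among graded rings, dimension two allows only rational values by \cite{brennerrational}, and dimension four allows a transcendental value which is independent of $p \ne 3$ by Theorem \ref{pi}. It would be interesting to know the least dimension in which Theorem \ref{main} holds.
\end{remark}

\end{document}
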